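\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{definition}[theo]{{\sc Definition}}

\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ovp}{\omega_\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\w}{\wedge}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calI}{\mathcal I}
\newcommand{\calJ}{\mathcal J}
\newcommand{\dC}{d_{\mathrm C}}
\newcommand{\Hbar}{\overline{(\mathcal H,d_{\mathrm C})}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}

\title[Ricci flow in an arbitrary K\"ahler class]
{Ricci flow in an arbitrary K\"ahler class: long-time existence on surfaces and Calabi--Ricci stability}
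\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The pseudo-Calabi flow extends the K\"ahler--Ricci flow to an arbitrary K\"ahler class. We prove that on a compact K\"ahler surface it exists for all time, from any initial metric. We also prove, in every dimension, that a solution defined for all time converges in the completion of Calabi's metric if and only if the class contains a metric of constant scalar curvature, and that it then converges smoothly and exponentially fast. On surfaces, this extends the stability theorem of Clarke--Rubinstein from the anticanonical class to all K\"ahler classes, and settles the existence and convergence conjectures for the flow.
\end{abstract}

\maketitle

\section{Introduction}

On a Fano manifold, the fate of the K\"ahler--Ricci flow is decided by its volume form alone. Clarke and Rubinstein \cite{CR} identified the completion of the space $\calH$ of K\"ahler metrics under Calabi's distance $\dC$ with a space of $L^1$ volume forms. They proved that a K\"ahler--Einstein metric exists precisely when the flow converges in this completion, and that such convergence is automatically smooth \cite[Theorem 6.3, Corollaries 6.7 and 6.8]{CR}. Darvas \cite{Da1} later extended this to $L^p$ versions of $\dC$. Clarke and Rubinstein asked whether there is a corresponding theorem in a general K\"ahler class, for flows whose fixed points are the constant scalar curvature K\"ahler (cscK) metrics \cite[\S7.4]{CR}. The purpose of this article is to prove one.

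The natural flow, which reduces to the normalized K\"ahler--Ricci flow when the class is proportional to $c_1(M)$, is
\begin{equation}\label{Flow}
\frac{\partial\om(t)}{\partial t}=-\Ric\om(t)+\theta(t),
\end{equation}
where $\theta(t)$ is the $\om(t)$-harmonic part of $\Ric\om(t)$. It appears in work of Guan \cite{G} and Rubinstein \cite{R} (cf.\ Simanca \cite{Si}), and was studied by Chen--Zheng \cite{CZ} under the name pseudo-Calabi flow. It is conjectured to exist for all time, and to converge to a cscK metric whenever there is one (\cite[Conjecture 8.3, Question 8.5]{CZ}, \cite[Conjecture 7.4]{R}).

The first main result is that on a compact K\"ahler surface \eqref{Flow} has a smooth solution for all time, in every K\"ahler class and from every initial metric (Theorem \ref{ExistThm}).

The second holds in all dimensions. A solution defined for all time converges with respect to $\dC$ if and only if its class contains a cscK metric, and in that case it converges exponentially fast in every $C^k$ norm. It even suffices that the volume forms be uniformly integrable along one sequence of times (Theorem \ref{StabThm}). On surfaces, the two results together give the full analogue of the Clarke--Rubinstein theorem and both conjectures (Corollary \ref{SurfCor}). We do not prove long-time existence in dimension three or more. There we do obtain an unconditional stability criterion, with the weak Calabi flow in place of \eqref{Flow} (Corollary \ref{MinCor}).

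Chen--Zheng proved short-time existence for \eqref{Flow}, and convergence for initial data near a cscK metric. Cheng--Tian \cite{CT} showed that it is enough for the volume forms to be uniformly close. The closest result to ours is that of Tian--Zheng \cite{TZ}, who proved both conjectures for torus-invariant metrics on toric manifolds. Zhang \cite{Z} proved existence, and convergence modulo automorphisms, for a time discretization of the flow. By contrast, a recent preprint constructs a finite-time singularity of the fourth order Calabi flow on $\mathbb{CP}^{10}$ \cite{O}.

The difficulty with \eqref{Flow} is that $\theta$ is determined by an elliptic equation for the evolving metric. Even after the volume form has been bounded, nothing is known about the ellipticity of that equation. In \cite{CT,TZ} the way out is a modulus of continuity for the potential of $\theta$. We show instead that on a surface $|\theta|$ satisfies a Hardy inequality with an arbitrarily small constant. The proof combines the Hodge index theorem for $\partial\bar\partial$-closed forms with an average over the directions of complex lines.

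Let $(M,J,\om)$ be a compact connected K\"ahler manifold of dimension $n\ge2$. Put $dd^c=\sqrt{-1}\partial\bar\partial$ and $V=\int_M\om^n$, and let $\calH$ be the space of K\"ahler forms $\ovp=\om+dd^c\vp$. We write
$$
\ovp^n=e^F\om^n,\qquad \mu=\ovp^n/V,\qquad v=\tr_{\ovp}\om,\qquad \chi=\Ric\om,
$$
and denote by $s$ the scalar curvature of $\ovp$ and by $\bar s$ its average. Unless otherwise indicated, $\Delta=\tr_{\ovp}dd^c$, $\nabla$ and all pointwise norms refer to $\ovp$, with $|\nabla f|^2=g^{i\bar\jmath}f_if_{\bar\jmath}$, and $\|\cdot\|$ is the norm of $L^2(\mu)$. Up to a constant factor, Calabi's metric assigns to $\dot\vp$ the length $\|\Delta\dot\vp\|$. A sequence converges in the completion $\Hbar$ if and only if its densities $e^F$ converge in $L^1(\om^n)$ \cite[\S5]{CR}. All constants may depend on $(M,J,\om)$.

The article is organized as follows. In \S\ref{PrelimSec} we fix notation and bound the entropy on finite time intervals. In \S\ref{VolSec} we show that the entropy controls the volume form. The Hardy inequality (Theorem \ref{HardyThm}) is proved in \S\ref{SurfSec}, the only place where $n=2$ is needed. Higher order estimates and long-time existence follow in \S\ref{ExistSec}, and the stability theorem in \S\ref{StabSec}. We close with some remarks in \S\ref{RemSec}.

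\section{The flow and the K-energy}\label{PrelimSec}

We use the standard functionals
\begin{gather*}
E(\vp)=\frac1{(n+1)V}\sum_{i=0}^n\int_M\vp\,\ovp^i\w\om^{n-i},\qquad
\Ent(\vp)=\int_MF\mu,\\
\calJ(\vp)=\bar sE(\vp)-\frac1V\sum_{i=0}^{n-1}\int_M\vp\,\chi\w\ovp^i\w\om^{n-1-i},\qquad
\calI(\vp)=E(\vp)-\int_M\vp\mu .
\end{gather*}
The K-energy is $\calK=\Ent+\calJ$. In terms of Aubin's functionals, $\calI=I-J$ is comparable to both $I$ and $J$. Potentials are normalized by $E(\vp)=0$ unless stated otherwise.

There is $\alpha>0$ such that $\int e^{-\alpha\psi}\om^n\le C$ for all $\om$-plurisubharmonic $\psi$ with $\sup\psi=0$ \cite{T}. By Jensen's inequality, for such $\psi$,
\begin{equation}\label{Skoda}
\int_M|\psi|\,\mu\le C(1+\Ent\vp).
\end{equation}
Also, $|\calJ(\vp)|\le C|E(\vp)|$ when $\vp\le0$. It follows that
\begin{equation}\label{Compare}
|\calJ|\le C(1+\calI),\qquad \calI+|\sup\vp|+\int_M|\vp|\mu\le C(1+\Ent\vp).
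\end{equation}

We need two analytic facts. First, by Ko\l odziej \cite{K1,K2}, a bound on $\|e^F\|_{L^2(\om^n)}$ bounds $\vp$ in a H\"older norm. Second, by Guo--Phong--Sturm \cite[Theorem 2]{GPS}, if $|F|\le\Lambda$ then the Green function of $\ovp$ is uniformly bounded below and uniformly bounded in $L^q$ for each $q<n/(n-1)$. Hence, for $f\ge0$,
\begin{equation}\label{Green}
\Delta u\ge-f\quad\Longrightarrow\quad \sup u\le\int_Mu\mu+C(\Lambda)\|f\|_{L^{2n}(\mu)}.
\end{equation}

The harmonic part of $\Ric\ovp$ is $\theta=\chi+dd^cP$, where
$$
\Delta P=\bar s-\tr_{\ovp}\chi,\qquad \int_MP\mu=0.
$$
Put $h=F+P-\Ent\vp$, so that $\Delta h=\bar s-s$. Then \eqref{Flow} reads $\dot\vp=h$, and with $\Box=\partial_t-\Delta$,
\begin{equation}\label{Evol}
\Box F=\bar s-\tr_{\ovp}\chi,\qquad \Box\vp=h-n+v,\qquad \frac{d\calK}{dt}=-\|\nabla h\|^2.
\end{equation}
Every smooth initial metric gives a unique smooth solution for a short time. Moreover, if the initial potential is sufficiently $C^{2,\beta}$-close to that of a cscK metric, the solution exists for all time and converges exponentially fast in every $C^k$ norm to a cscK metric. Both facts are due to Chen--Zheng \cite[Theorems 1.1, 1.3 and 4.1]{CZ}; see also \cite[Theorem 1.2]{CT}.

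\begin{lem}\label{EntLem}
Along the flow, $|\frac{d}{dt}\calI|\le C\calI^{1/2}\|\nabla h\|$ and
$$
1+\Ent\vp(t)\le Ce^{Ct}(1+\Ent\vp(0)).
$$
\end{lem}

\begin{proof}
We have $\frac d{dt}\calI=\int\langle\nabla\vp,\nabla h\rangle\mu$ and $\|\nabla\vp\|^2\le nI\le C\calI$, which gives the first claim. By \eqref{Compare}, for large $A$ the quantity $Y=\calK+A(1+\calI)$ satisfies $1+\Ent+\calI\le Y\le C(1+\Ent)$. Finally,
$\dot Y\le-\|\nabla h\|^2+C\calI^{1/2}\|\nabla h\|\le CY$.
\end{proof}

\section{The volume form along the flow}\label{VolSec}

Here we bound $F$ in terms of the entropy. The comparison with an auxiliary Monge--Amp\`ere equation is an idea of Chen--Cheng \cite{CC1}. Related estimates for the flow appear in \cite{CT} and, in the toric case, in \cite{TZ}.

\begin{lem}\label{BarrierLem}
Suppose that $\Ent\vp\le\Lambda$, and that $w\in C^\infty(M)$ satisfies $|\Delta w|\le B(1+v)$ and $|\int w\mu|\le B$. For each $\eps\in(0,1]$ there is a K\"ahler potential $\psi$ with $\sup\psi=0$ and
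$$
w\le C(\Lambda,B,\eps)-\eps\psi.
$$
If also $\|e^F\|_{L^2(\om^n)}\le\Lambda$, then $|w|\le C(\Lambda,B)$.
\end{lem}

\begin{proof}
Suppose first that a smooth function $u$ and constants $a>0$, $b$, $m$, $\delta\in(0,1)$ satisfy
$$
\Delta u\ge av-b,\qquad \mu\{u\ge m\}<\delta,\qquad na\delta^{-1/n}>b.
$$
Choose a smooth $\lambda$ with $0<\lambda\le1/\delta$, $\int\lambda\mu=1$, and $\lambda=1/\delta$ on $\{u\ge m\}$. By Yau's theorem \cite{Y}, solve $\om_\psi^n=\lambda\ovp^n$ with $\sup\psi=0$. On $\{u\ge m\}$, the arithmetic-geometric mean inequality gives $\Delta(u+a\psi)\ge na\delta^{-1/n}-b>0$. So $u+a\psi$ attains its maximum where $u<m$, and
\begin{equation}\label{Barrier}
u\le m-a\psi.
\end{equation}

Now fix $A\ge B+1$ with $n(A-B)(3/2)^{1/n}>An+B$. The functions $u_\pm=\pm w-A\vp$ satisfy $\Delta u_\pm\ge(A-B)v-(An+B)$. Let $m_\pm$ be the largest number with $\mu\{u_\pm\ge m_\pm\}\ge2/3$. By \eqref{Barrier} with $\delta=2/3$,
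\begin{equation}\label{Barrier2}
u_\pm\le m_\pm+1-A\psi_\pm,\qquad \sup\psi_\pm=0,\qquad \om_{\psi_\pm}^n\le\tfrac32\ovp^n.
\end{equation}
Integrating and using \eqref{Skoda} and \eqref{Compare}, we get $m_\pm\ge-C$. The two sets $\{u_\pm\ge m_\pm\}$ meet in a set of measure at least $1/3$, on which $m_++m_-\le-2A\vp$. Hence $m_++m_-\le6A\int|\vp|\mu\le C$, and so $|m_\pm|\le C$.

If $e^F$ is bounded in $L^2$, then $\vp$ and $\psi_\pm$ are bounded, and \eqref{Barrier2} bounds $|w|$. In general, \eqref{Barrier2} and \eqref{Skoda} give $\mu\{u_+\ge m\}\le C/m$ for $m>0$. Apply \eqref{Barrier} to $u_+$ with $a=\eps$, $\delta$ small and $m$ large, and use $w\le u_++A\sup\vp$.
\end{proof}

\begin{prop}\label{CzeroProp}
Let $\ell\in(0,1]$. If $\Ent\vp(t)\le\Lambda$ for $t\in[0,\ell]$, then $|F|+|P|+|\vp|\le C(\Lambda,\ell)$ at $t=\ell$.
\end{prop}

\begin{proof}
Choose $B$ with $|\Box F|\le B(1+v)$, and put $A=B+2$ and $\eps=\min\{1,\alpha\ell/4\}$. By Lemma \ref{BarrierLem} and a partition of unity in $t$, there is a smooth family $\psi_t$ such that
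\begin{equation}\label{PsiT}
-A\vp-\tfrac A{A-1}\,tP\le C-\eps\psi_t\qquad\text{on }M\times[0,\ell].
\end{equation}
Each $\psi_t$ is a convex combination of K\"ahler potentials with supremum zero. We have no control on $\partial_t\psi_t$, so we average in time:
$$
w(t)=(A-1)\int_0^1r^{A-2}\psi_{rt}\,dr .
$$
Then $w(0)=\psi_0$ and $t\dot w=(A-1)(\psi_t-w)$. By convexity, $w\le0$, $-\Delta w\le v$ and $\int e^{-\alpha w}\om^n\le C$.

Let $Z=tF-A\vp+\eps w$. By \eqref{Evol}, $\Box Z\le C-(A-1)F-AP+\eps\dot w$. Therefore, by \eqref{PsiT},
$$
\frac t{A-1}\Box Z\le C-Z-A\vp-\tfrac A{A-1}\,tP+\eps\psi_t\le C-Z.
$$
At $t=0$ we have $Z\le C$, again by \eqref{PsiT}. The maximum principle gives $Z\le C$. Thus $2F\le C-\alpha w$ for $t\ge\ell/2$, and $e^F$ is bounded in $L^2$. Ko\l odziej's estimate and Lemma \ref{BarrierLem} now bound $|\vp|$ and $|P|$ on $[\ell/2,\ell]$.

On this interval, $Z_\pm=\pm(t-\ell/2)F-A\vp$ satisfies
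$$
\Box Z_\pm\le C-(A\mp1)F-v\le C-(A\mp1)F-ne^{-F/n}.
$$
The right-hand side is negative when $|F|$ is large. So $|F|\le C$ at any maximum point of $Z_\pm$ with $t>\ell/2$. Hence $Z_\pm\le C$, which bounds $|F|$ at $t=\ell$.
\end{proof}

\section{The harmonic Ricci form on a surface}\label{SurfSec}

This section concerns a single metric; the flow plays no role. We prove the following inequality.

\begin{theo}\label{HardyThm}
Let $n=2$ and $|F|\le\Lambda$. For every $\eps>0$ there is $C=C(\eps,\Lambda)$ such that, for all $f\in C^\infty(M)$,
$$
\int_M|\theta|f^2\mu\le\eps\int_M|\nabla f|^2\mu+C\int_Mvf^2\mu.
$$
\end{theo}

Throughout the section $n=2$ and $|F|\le\Lambda$, and constants may depend on $\Lambda$. By Lemma \ref{BarrierLem}, $\vp$ and $P$ are bounded. The primitive part of $\theta$ is
$$
\theta_0=\theta-\tfrac{\bar s}2\ovp=\chi_0+dd^cQ,\qquad \chi_0=\chi-\tfrac{\bar s}2\om,\qquad Q=P-\tfrac{\bar s}2\vp .
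$$
Since $\theta_0\w\ovp=0$, the measure
$$
\nu:=-\theta_0\w\theta_0=\tfrac12|\theta_0|^2\ovp^2
$$
is nonnegative. Fix finitely many holomorphic charts, each defined near the closure of the ball $B(0,3)\subset\mathbb C^2$, such that the balls $B(0,1)$ cover $M$. We work in one of them.

\subsection{Non-concentration}

We begin with the Hodge index theorem for $dd^c$-closed forms (cf.\ \cite{Bu,L,FS}).

\begin{lem}\label{HodgeLem}
On smooth real $(1,1)$-forms $U$ with $dd^cU=0$, the quadratic form
$$
q(U)=\frac1V\Big(\int_MU\w\ovp\Big)^2-\int_MU\w U
$$
is nonnegative.
\end{lem}

\begin{proof}
Let $a=V^{-1}\int U\w\ovp$, and choose $u$ so that $U'=U-a\ovp+dd^cu$ is primitive. Then $U'\w U'\le0$, while $\int U'\w U'=-q(U)$ by Stokes' theorem.
\end{proof}

\begin{prop}\label{LogProp}
For every $\eps>0$ there is $\rho=\rho(\eps,\Lambda)\in(0,1)$ such that, for all $x\in B(0,2)$,
$$
\int_{B(x,\rho)}\log\frac\rho{|y-x|}\,d\nu(y)\le\eps.
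$$
\end{prop}

\begin{proof}
We write $\nu$, up to a fixed smooth form, as $dd^c$ of a nonnegative $(1,1)$-form $T$. We then use Lemma \ref{HodgeLem} to show that $T$ has little mass at one of many widely separated scales.

\smallskip
\emph{Step 1: the form $T$.} Since $Q$ is bounded, there is a uniform $C_0$ such that
$$
T=\sqrt{-1}\,\partial Q\w\bar\partial Q-2Q\chi_0+C_0\om\ge0.
$$
From $dd^c(\sqrt{-1}\,\partial Q\w\bar\partial Q)=-(dd^cQ)^2$ we get
\begin{equation}\label{ddcT}
dd^cT=\nu+\chi_0^2.
\end{equation}
Also $T=dd^c(Q^2/2)-Q\theta_0-Q\chi_0+C_0\om$. So for a uniform $C_1$, and the bounded function $w=Q^2/2-C_1\vp$,
\begin{equation}\label{traceT}
T\w\ovp\le dd^cw\w\ovp+C_1\ovp^2 .
\end{equation}
Solve $dd^cH\w\ovp=-dd^cT$ with $\min H=0$. By \eqref{ddcT}, $\Delta H\le C$, so \eqref{Green} gives $\int H\ovp^2\le C$. The form $T_1=T+H\ovp$ is $dd^c$-closed and nonnegative. It satisfies $\int T_1\w\ovp\le C$ by \eqref{traceT}, and $T_1^2\ge H^2\ovp^2$. Therefore
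\begin{equation}\label{Tone}
q(T_1)+\int_MH^2\ovp^2\le C.
\end{equation}

\emph{Step 2: test forms at one scale.} Fix a cutoff $\eta$ supported in $B(0,3)$ and equal to $1$ on $B(0,5/2)$. For $r\le1/3$ put $k=\log(1/r)$ and
$$
\psi_r(y)=a\,\eta(y)\log\frac{|y-x|^2+r^2}{100},
$$
where $a>0$ is so small that $\om_{\psi_r}>0$ for all $x$ and $r$. Then $-Ck\le\psi_r\le0$. Define
$$
S_r=-\psi_r(\om+\om_{\psi_r})\ge0,\qquad\text{so that}\qquad dd^cS_r=\om^2-\om_{\psi_r}^2.
$$
The measure $dd^cS_r$ has total variation at most $2V$, and
\begin{equation}\label{Slower}
S_r\ge ckr^{-2}\om\quad\text{on }B(x,r).
\end{equation}
Since $|y|^{-2}\log|y|$ is locally integrable in $\mathbb C^2$, we have $\int S_r\w\om\le C$. Hence
$$
\int_MS_r\w\ovp=\int_MS_r\w\om+\int_M\vp\,dd^cS_r\le C.
$$
Next, let $R_r=G_r\ovp$, where $G_r$ is determined by $dd^cR_r=dd^cS_r$ and $\min G_r=0$. Then $-Cr^{-4}\le\Delta G_r\le C$, and \eqref{Green} gives
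$$
\int_MR_r\w\ovp\le C,\qquad G_r\le Cr^{-4}.
$$
For any K\"ahler potential $\psi$,
$$
\int_MR_r\w\om_\psi=\int_MR_r\w\ovp+\int_M(\psi-\vp)\,dd^cR_r\le C(1+\sup|\psi|).
$$
Take $\psi=0$ and $\psi=\psi_{r'}$, and let $k'=\log(1/r')$. This gives the first of the following bounds; the second comes from the bound on $G_r$:
\begin{equation}\label{Cross}
\int_MR_r\w S_{r'}\le Ck'^{\,2},\qquad \int_MR_r\w S_{r'}\le Cr^{-4}.
\end{equation}

\emph{Step 3: many scales.} Let $m\ge3$ be an integer. Define $r_i=e^{-k_i}$ by $r_1=1/m$ and $k_{i+1}=r_i^{-4}$. In particular, $k_1\ge1$ and $k_{i+1}\ge2k_i$. Put
$$
S=\sum_{i=1}^m\frac{S_{r_i}}{k_i},\qquad G=\sum_{i=1}^m\frac{G_{r_i}}{k_i},\qquad R=G\ovp,\qquad U=S-R.
$$
Then $dd^cU=0$. As $\sum1/k_i\le2$, the integrals $\int S\w\ovp$ and $\int R\w\ovp$, and the total variation of $dd^cR$, are bounded independently of $m$. Use the first bound in \eqref{Cross} when $j\le i$, and the second when $j>i$:
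$$
\int_MR\w S=\sum_{i,j}\frac1{k_ik_j}\int_MR_{r_i}\w S_{r_j}
\le C\sum_{i=1}^m\Big(\sum_{j\le i}\frac{k_j}{k_i}+\sum_{j>i}\frac{k_{i+1}}{k_j}\Big)\le Cm.
$$
Since $U^2\ge G^2\ovp^2-2R\w S$, it follows that
\begin{equation}\label{Ubound}
q(U)+\int_MG^2\ovp^2\le Cm.
\end{equation}
Now
$$
\int_MT\w S\le\int_MT_1\w S=\int_MT\w R+\int_MHG\,\ovp^2+\int_MT_1\w U.
$$
By \eqref{traceT}, the first term on the right is at most $\int w\,dd^cR+C_1\int R\w\ovp\le C$. Both terms in \eqref{Tone}, and both in \eqref{Ubound}, are nonnegative by Lemma \ref{HodgeLem}. So the second term is at most $C\sqrt m$, by the Cauchy--Schwarz inequality in $L^2$. The third is at most $C+\sqrt{q(T_1)q(U)}\le C\sqrt m$, by the Cauchy--Schwarz inequality for $q$. In view of \eqref{Slower}, we have proved
$$
\sum_{i=1}^mr_i^{-2}\int_{B(x,r_i)}T\w\om\le C\sqrt m .
$$
Hence for some $r\in\{r_1,\dots,r_m\}$,
\begin{equation}\label{GoodScale}
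r^{-2}\int_{B(x,r)}T\w\om\le Cm^{-1/2}.
\end{equation}

\emph{Step 4: conclusion.} On $B(x,r)$ let
$$
\zeta(y)=\log\frac{r^2}{|y-x|^2}-1+\frac{|y-x|^2}{r^2},
$$
and extend $\zeta$ by zero. It is nonnegative, lies in $W^{2,1}$, and satisfies $dd^c\zeta\le Cr^{-2}\om$ on $B(x,r)$. By \eqref{ddcT} and \eqref{GoodScale},
$$
\int_M\zeta\,d\nu=\int_MT\w dd^c\zeta-\int_M\zeta\chi_0^2\le Cm^{-1/2}+Cm^{-4}.
$$
On $B(x,r/e)$ we have $\zeta\ge\log(r/|y-x|)$. So $\rho=r_m/e$ has the required property once $m$ is large in terms of $\eps$ and $\Lambda$.
\end{proof}

\subsection{The Hardy inequality}

\begin{proof}[Proof of Theorem \ref{HardyThm}]
Let $\rho$ be given by Proposition \ref{LogProp}, and let $x_0\in B(0,1)$. Suppose first that $f$ is supported in $B=B(x_0,\rho/3)$. Let $b$ be the product of $|\theta_0|^2$ with a cutoff that equals $1$ on $B$ and is supported in $B(x_0,2\rho/3)$. Recall that $\mu$ is uniformly comparable to Lebesgue measure $dy$.

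For a unit vector $e\in\mathbb C^2$, choose unitary coordinates $y=(z,w)$ with $z=\langle y,e\rangle$. Let $b_e(z)$ be the integral of $b$ over the line through $(z,0)$ in the $w$-direction. On each such line apply the Cauchy--Schwarz inequality, and then the planar Sobolev inequality $\|f^2\|_{L^2}\le C\|\nabla(f^2)\|_{L^1}$. This gives
$$
\int|\theta_0|f^2\,dy\le C\int\sqrt{b_e(z)}\,|f|\,|f_w|\,dy.
$$
Let $g$ be the matrix of $\ovp$ in these coordinates. Then $|f_w|^2\le g_{w\bar w}|\nabla f|^2$, and in dimension two $g_{w\bar w}=g^{z\bar z}\det g\le Cg^{z\bar z}$. The smooth plurisubharmonic function
$$
\psi_e(x)=\int\log|\langle x-y,e\rangle|\,b(y)\,dy
$$
depends only on $z$, and $\Delta\psi_e=\frac\pi2g^{z\bar z}b_e$. Therefore
\begin{equation}\label{Slice}
\Big(\int|\theta_0|f^2\mu\Big)^2\le C\|\nabla f\|^2\int f^2\Delta\psi_e\,\mu .
\end{equation}
We have no bound on the individual functions $\psi_e$. However, their average over $e\in S^3$ is, up to an additive constant,
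$$
\Psi(x)=\int\log\frac{|x-y|}\rho\,b(y)\,dy,
$$
and Proposition \ref{LogProp} gives $-C_2\eps\le\Psi\le0$ on $B$. So $W=C_2\eps-\Psi$ is superharmonic, with $C_2\eps\le W\le2C_2\eps$ on $B$. Integrating by parts,
$$
\frac1{2C_2\eps}\int f^2\Delta\Psi\,\mu\le\int f^2\frac{-\Delta W}W\mu
=\|\nabla f\|^2-\|\nabla f-f\nabla\log W\|^2\le\|\nabla f\|^2.
$$
Averaging \eqref{Slice} over $e$, we obtain $\int|\theta_0|f^2\mu\le C\sqrt\eps\,\|\nabla f\|^2$.

For general $f$, cover $M$ by finitely many such balls and take subordinate smooth functions $\eta_a$ with $\sum\eta_a^2=1$. Then
$$
\sum_a\|\nabla(\eta_af)\|^2=\|\nabla f\|^2+\int f^2\sum_a|\nabla\eta_a|^2\mu\le\|\nabla f\|^2+C(\rho)\int vf^2\mu.
$$
Since $|\theta|\le|\theta_0|+C$, $v\ge2e^{-\Lambda/2}$, and $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Long-time existence}\label{ExistSec}

We return to the flow, and to arbitrary $n$.

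\begin{theo}\label{ExistThm}
On a compact K\"ahler surface, the flow \eqref{Flow} starting at any K\"ahler metric has a smooth solution for all $t\ge0$.
\end{theo}

The remaining ingredient is the following estimate. Its case (b) is needed only in \S\ref{StabSec}; a result of that type is due to Cheng--Tian \cite{CT}. We treat both cases together, by weighted integral estimates in the spirit of \cite{CH,CC1}.

\begin{prop}\label{HigherProp}
For every $\Lambda$ there is $\eps_0>0$ with the following property. Suppose that a solution satisfies $|F|+|P|+|\vp|\le\Lambda$ on $M\times[0,\ell]$, where $\ell\le1$, and that either
$$
\text{\rm(a) }\ n=2,\qquad\text{or}\qquad\text{\rm(b) }\ |P|\le\eps_0\ \text{ on }M\times[0,\ell].
$$
Then $\|\vp(\ell)\|_{C^k(M,\om)}\le C(\Lambda,\ell,k)$ for all $k$.
\end{prop}

\begin{proof}
Note that $v\ge c>0$, so $|\Box F|+|\Delta P|+|\Delta\vp|\le Cv$. Consider the measure $\sigma=e^{(F^2-F)/2}\mu$, which is comparable to $\mu$. For a positive function $U$ and an exponent $p\ge4\Lambda^2+2$, put
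$$
D=\int U^p\big(|\nabla\log U|^2+|\nabla F|^2\big)\sigma .
$$
Only two values of $p$ will be used, and constants may depend on them. Since $\dot\sigma=(F+\frac12)\dot F\sigma$, integration by parts gives
\begin{multline*}
\frac d{dt}\int U^p\sigma=\int U^p\Big(p\frac{\Box U}U+(F+\tfrac12)\Box F\Big)\sigma\\
-\int U^p\Big(p(p-1)|\nabla\log U|^2+2pF\langle\nabla\log U,\nabla F\rangle+(F^2+\tfrac34)|\nabla F|^2\Big)\sigma .
\end{multline*}
The cross term is bounded by $(F^2+\frac12)|\nabla F|^2+\frac{p^2F^2}{F^2+1/2}|\nabla\log U|^2$. By the choice of $p$,
\begin{equation}\label{Energy}
\frac d{dt}\int U^p\sigma\le-\tfrac14D+p\int U^{p-1}\Box U\,\sigma+C\int vU^p\sigma.
\end{equation}

In case (a), Theorem \ref{HardyThm} with $f=U^{p/2}$ gives, for every $\delta>0$,
\begin{equation}\label{CaseA}
\int|\theta|U^p\sigma\le\delta D+C_\delta\int vU^p\sigma.
\end{equation}
For case (b), let $u$ be $P$ or $\vp$. Integrating $uU^p\Delta u$ by parts against $\mu$ gives
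\begin{equation}\label{CaseB}
\int|\nabla u|^2U^p\sigma\le C\sup|u|\,\Big(D+\int vU^p\sigma\Big).
\end{equation}
The constants in \eqref{Energy}--\eqref{CaseB} do not depend on $U$.

\smallskip
\emph{Step 1: the trace.} Let $U=ve^{-A\vp}$. The Chern--Lu inequality for \eqref{Flow} reads $\Box\log v\le Cv-\langle\theta,\om\rangle/v$. Together with \eqref{Evol}, it gives
$$
\frac{\Box U}U\le\Box\log U\le(C-A)v+CA-\frac{\langle\theta,\om\rangle}v.
$$
We claim that, with $C'$ independent of $A$,
\begin{equation}\label{ThetaOne}
p\,\Big|\int\frac{\langle\theta,\om\rangle}vU^p\sigma\Big|\le\tfrac18D+C'\int vU^p\sigma,
\end{equation}
provided in case (b) that $\eps_0$ is small in terms of $A$ and $\Lambda$. In case (a) this follows from \eqref{CaseA}, since $|\om|\le v$. In case (b) write $\theta=\chi+dd^cP$, and note that $|\langle\chi,\om\rangle|\le Cv^2$. Since $\om$ is closed, its divergence with respect to $\ovp$ is $\nabla v$. Integrating by parts and using \eqref{CaseB}, we bound the contribution of $dd^cP$ by
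$$
C\int|\nabla P|\big(|\nabla\log U|+A|\nabla\vp|+|\nabla F|\big)U^p\sigma\le C(1+A)\sqrt{\eps_0}\Big(D+\int vU^p\sigma\Big).
$$
This proves \eqref{ThetaOne}.

Now fix $A$ large, and then $\eps_0$ small. Since $U$ is comparable to $v$, \eqref{Energy} yields
\begin{equation}\label{ODE}
\frac d{dt}\int U^p\sigma\le C-c\int U^{p+1}\sigma\le C-c'\Big(\int U^p\sigma\Big)^{1+1/p}.
\end{equation}
Hence $\int v^p\mu\le C(1+t^{-p})$, whatever the initial value.

\smallskip
\emph{Step 2: the gradient of $F$.} Fix $p>n^2$ with $p\ge4\Lambda^2+2$. By Step 1 for the exponent $p+1$, we have $\int v^{p+1}\mu\le C$ for $t\ge\ell/4$. Let $U=1+|\nabla F|^2$, and write $|\nabla^2F|^2=|\nabla\nabla F|^2+|\nabla\bar\nabla F|^2$. Bochner's formula gives
$$
\Box U=-|\nabla^2F|^2-\theta(\nabla F,\bar\nabla F)+2\langle\nabla F,\nabla\Box F\rangle.
$$
Put $N=\int U^{p-1}|\nabla^2F|^2\sigma$, and note that $|\nabla U|\le C|\nabla F||\nabla^2F|$. Integrating by parts,
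\begin{align*}
2p\int U^{p-1}\langle\nabla F,\nabla\Box F\rangle\sigma&\le C\int vU^{p-1}\big(|\nabla^2F|+|\nabla F|^2\big)\sigma\\
&\le\tfrac12N+C\int(v^2U^{p-1}+vU^p)\sigma .
\end{align*}
Moreover,
$$
p\,\Big|\int U^{p-1}\theta(\nabla F,\bar\nabla F)\sigma\Big|\le\tfrac18D+\tfrac12N+C\int vU^p\sigma.
$$
In case (a) this is \eqref{CaseA}. In case (b) the term with $\chi$ is at most $C\int vU^p\sigma$. After an integration by parts, the term with $dd^cP$ is at most $C(\int|\nabla P|^2U^p\sigma)^{1/2}(N+D)^{1/2}$, and we use \eqref{CaseB}, decreasing $\eps_0$ if necessary.

Since $D\ge\int U^p(U-1)\sigma$, Young's inequality and \eqref{Energy} now give \eqref{ODE} for this $U$ and $t\ge\ell/4$. So $\int|\nabla F|^{2p}\mu\le C$ for $t\ge\ell/2$.

\smallskip
\emph{Step 3: higher derivatives.} We have $|\nabla F|_\om^2\le|\nabla F|^2\tr_\om\ovp\le Cv^{n-1}|\nabla F|^2$. By H\"older's inequality, $F$ is bounded in $W^{1,q}(M,\om)$ for $t\ge\ell/2$, where $q=2p/n>2n$. Chen--He \cite{CH} proved that, for $q>2n$, such a bound implies a bound on $\vp$ in $W^{3,q}(M,\om)$. Thus $\vp(t)$ is bounded in $C^{2,\beta}$ for some $\beta>0$, and $\ovp$ is uniformly equivalent to $\om$.

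As $\dot\vp$ is bounded, interpolation shows that $\ovp$ is H\"older continuous in space and time. Interior parabolic Schauder estimates for the first equation in \eqref{Evol} bound $F(t)$ in some $C^{2,\beta'}$. Elliptic Schauder estimates for $\ovp^n=e^F\om^n$ then bound $\vp(t)$ in $C^{4,\beta'}$. Repeating these steps gives all the $C^k$ bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ExistThm}]
Suppose the maximal existence time $T$ is finite. By Lemma \ref{EntLem}, the entropy is bounded on $[0,T)$. By Propositions \ref{CzeroProp} and \ref{HigherProp}(a), applied on subintervals of a fixed length, $F$ and all the $C^k$ norms of $\vp$ are bounded on $[T/2,T)$. So are the $C^k$ norms of $\dot\vp=h$. Thus $\vp(t)$ converges smoothly to a K\"ahler potential as $t\to T$. Short-time existence extends the solution, a contradiction.
\end{proof}

\section{Distance, stability, and constant scalar curvature}\label{StabSec}

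\subsection{Calabi--Ricci stability of a K\"ahler class}

The second main result is the following.

\begin{theo}\label{StabThm}
Let $\{\om(t)\}_{t\ge0}\subset\calH$ solve \eqref{Flow} on a compact K\"ahler manifold of dimension $n\ge2$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\calH$ contains a cscK metric.
\item[(ii)] The densities $\om(t_j)^n/\om^n$ are uniformly integrable for some sequence $t_j\to\infty$.
\item[(iii)] $\om(t)$ converges in $\Hbar$.
\item[(iv)] The flow has finite $\dC$-length, that is, $\int_0^\infty\|s-\bar s\|\,dt<\infty$.
\item[(v)] $\om(t)$ converges to a cscK metric, exponentially fast in every $C^k$ norm.
\end{enumerate}
\end{theo}

We extend \cite[Definition 6.2]{CR} in the obvious way.

\begin{definition}
A K\"ahler class is Calabi--Ricci stable if every solution of \eqref{Flow} in it exists for all time and converges in $\Hbar$.
\end{definition}

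Compact subsets of $L^1$ are uniformly integrable, so Theorems \ref{ExistThm} and \ref{StabThm} give:

\begin{cor}\label{SurfCor}
A K\"ahler class on a compact surface is Calabi--Ricci stable if and only if it contains a cscK metric. If it does, every solution of \eqref{Flow} converges to one, smoothly and exponentially fast. If it does not, every solution eventually leaves each compact subset of $\Hbar$.
\end{cor}

The proof in \cite{CR} rests on Perelman's estimates and on multiplier ideal sheaves, which are not available here. We use weak Mabuchi geodesics instead, and recall the facts needed. Given two K\"ahler potentials and $\eps>0$, the equation
\begin{equation}\label{EpsGeod}
c\,\om_u^n=\eps\,\om^n,\qquad c:=\ddot u-|\nabla\dot u|^2,
\end{equation}
has a smooth solution $\{u_t\}_{t\in[0,1]}$ joining them. As $\eps\to0$, these solutions converge in $C^1$ to the weak geodesic \cite{Ch}. The weak geodesic is convex in $t$ and satisfies $|\dot u|\le\sup|u_1-u_0|$. Along it, $E$ is affine and the law of $\dot u_t$ under $\om_{u_t}^n$ is constant \cite{Be}. By Berman--Berndtsson \cite[Theorem 1.1, Lemma 3.5]{BB}, $\calK$ is convex along it, and
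\begin{equation}\label{Slope}
\calK(u_1)-\calK(u_0)\ge\frac1V\int_M\dot u_0\,(\bar s-s(\om_{u_0}))\,\om_{u_0}^n.
\end{equation}

We also use the following. A sequence of finite energy potentials with bounded entropy and bounded supremum has an $L^1$-convergent subsequence along which $E$ converges to its value at the limit \cite[Theorem 2.17]{BBEGZ}. Under such convergence $\calK$ is lower semicontinuous, and its infimum over finite energy potentials equals $\inf_\calH\calK$ \cite{BDL1}. Finite energy minimizers are smooth cscK potentials \cite{CC2}. Hence:
\begin{equation}\label{Minimizer}
\parbox{0.8\textwidth}{\it A minimizing sequence for $\calK$ with bounded entropy has a subsequence converging in $L^1$ to a smooth cscK potential.}
\end{equation}

\subsection{Uniform integrability and entropy}

A $\dC$-convergent sequence need not have bounded entropy. We show that it does if its K-energy is bounded above. The argument is inspired by Darvas' study of geodesic rays lying above a potential of full mass \cite{Da2}.

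\begin{prop}\label{UIProp}
If $\calK(\vp_j)$ is bounded above and the densities $\om_{\vp_j}^n/\om^n$ are uniformly integrable, then $\Ent\vp_j$ is bounded.
\end{prop}

\begin{proof}
Normalize $\sup\vp_j=0$ and let $L_j=-E(\vp_j)$. Since $\Ent\vp_j\le\calK(\vp_j)+CL_j$, it suffices to bound $L_j$. Suppose that $L_j\to\infty$ along a subsequence. Let $u$ be the weak geodesic from $0$ to $\vp_j$, and put $w_j=u_{1/L_j}\le0$. Then $E(w_j)=-1$, and $\calK(w_j)\le C$ by convexity. So $\Ent w_j\le C$.

Convexity in $t$ gives $w_j\ge\dot u_0/L_j$ and $\dot u_1\ge\vp_j$. Hence, for each $\delta>0$,
$$
\int_{\{w_j<-\delta\}}\om^n\le\int_{\{\dot u_0<-\delta L_j\}}\om^n=\int_{\{\dot u_1<-\delta L_j\}}\om_{\vp_j}^n\le\int_{\{\vp_j<-\delta L_j\}}\om_{\vp_j}^n .
$$
The set $\{\vp_j<-\delta L_j\}$ has $\om^n$-measure at most $C/(\delta L_j)$. By uniform integrability, the right-hand side tends to zero. Thus $w_j\to0$ in measure, and in particular $\sup w_j$ is bounded. By compactness, $E(w_j)\to0$ along a subsequence. This contradicts $E(w_j)=-1$.
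\end{proof}

This already gives a stability criterion that needs no existence hypothesis. Recall that the weak Calabi flow \cite{St,BDL1} is defined for all time.

\begin{cor}\label{MinCor}
On a compact K\"ahler manifold the following are equivalent.
\begin{enumerate}
\item[(a)] $\calH$ contains a cscK metric.
\item[(b)] Some trajectory of the weak Calabi flow converges in $\Hbar$ along a sequence of times tending to infinity.
\item[(c)] Some minimizing sequence for $\calK$ in $\calH$ converges in $\Hbar$.
\end{enumerate}
\end{cor}

\begin{proof}
Darvas \cite{Da1} showed that (a) implies the $\dC$-convergence of every trajectory. Along a trajectory, $\calK$ is finite for $t>0$ and tends to its infimum \cite{St,BDL1}. Each potential of finite K-energy can be approximated by smooth ones, simultaneously in K-energy and in $\dC$ \cite{BDL1,Da1}. So (b) implies (c). Finally, (c) implies (a) by Proposition \ref{UIProp} and \eqref{Minimizer}.
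\end{proof}

\subsection{The slope of the K-energy}

The flow dissipates $\|\nabla h\|^2$, which does not control the Calabi energy. The next lemma shows that it nevertheless controls how far $\calK$ is from its infimum. The proof is a weighted version of Chen's computation along \eqref{EpsGeod} in \cite{Ch}.

\begin{lem}\label{SlopeLem}
Let $|F|\le\Lambda$, and let $\psi$ be a K\"ahler potential. Then
$$
\calK(\vp)-\calK(\psi)\le C(\Lambda,\psi)\,\|\nabla h\|\,(1+\|\nabla h\|).
$$
\end{lem}

\begin{proof}
Let $u$ solve \eqref{EpsGeod} with $u_0=\vp$ and $u_1=\psi$. For small $\eps$ we have $|\dot u|\le L$, with $L=L(\Lambda,\psi)$. We will show that, for small $\eps$,
\begin{equation}\label{Tangent}
\|\nabla\dot u_0\|\le C(1+\|\nabla F\|).
\end{equation}
This suffices. Indeed, $\|\nabla P\|^2=-\int P\Delta P\,\mu\le C$, so $\|\nabla F\|\le\|\nabla h\|+C$. And \eqref{Slope} gives $\calK(\vp)-\calK(\psi)\le\lim_{\eps\to0}\int\langle\nabla\dot u_0,\nabla h\rangle\mu$.

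For the rest of the proof, $F$, $\mu$, $v$ and $\nabla$ refer to $\om_{u_t}$, so that $c=\eps e^{-F}$. Let $X=\partial_t-\dot u^i\partial_i$, where $\dot u^i=g^{i\bar\jmath}\dot u_{\bar\jmath}$. For any function $f$,
$$
\frac d{dt}\int f\mu=\int Xf\,\mu=\int\bar Xf\,\mu .
$$
Direct computation gives $X\dot u=\bar X\dot u=c$, $\bar X\dot u^i=c^i=-cF^i$, and $cXF=\nabla_i(c\dot u^i)$. From $\dot F=\Delta\dot u$, $\ddot F=\Delta\ddot u-|\nabla\bar\nabla\dot u|^2$, $dd^cF=\chi-\Ric\om_u$ and Bochner's formula for $|\nabla\dot u|^2$, we get (cf.\ \cite{Sc})
$$
\bar XXF=\Delta c+|\nabla\nabla\dot u|^2+\chi(X,\bar X)+c|\nabla F|^2 .
$$
Here $\chi(X,\bar X)=\chi_{i\bar\jmath}\dot u^i\dot u^{\bar\jmath}$, and similarly for $\om(X,\bar X)$ below.

Let $\eta(y)=(L+1-y)^{1/2}$, and evaluate $\eta$ and its derivatives at $\dot u$. Put $Y(t)=\int\eta\,XF\,\mu$. Then
\begin{equation}\label{Yint}
\frac d{dt}\int\eta F\mu=Y+\int\eta'cF\mu,
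\end{equation}
so $Y$ is real. Integrating by parts,
\begin{align*}
\dot Y&=\int\big(\eta'cXF+\eta\,\bar XXF\big)\mu\\
&\ge\int c\big(-\eta''|\nabla\dot u|^2+\eta'\langle\nabla\dot u,\nabla F\rangle+\eta|\nabla F|^2\big)\mu-C\int\om(X,\bar X)\mu .
\end{align*}
The first integral on the last line is nonnegative, because $\eta'^2\le-4\eta\eta''$. For the second, another integration by parts gives
$$
\frac d{dt}\int\dot u\,v\,\mu=\int\big(\om(X,\bar X)+cv\big)\mu,
$$
and $|\int\dot u\,v\,\mu|\le nL$. Hence $Y(t)\ge Y(0)-C$ on $[0,1]$.

Next, $c\mu=\eps\om^n/V$, $|F|\le e^F+\log(1+c/\eps)$, and $\int_0^1c\,dt\le\int_0^1\ddot u\,dt\le2L$. By Jensen's inequality,
$$
\int_0^1\!\!\int|\eta'cF|\,\mu\,dt\le\eps\big(1+\log(1+2L/\eps)\big)\le C.
$$
Integrating \eqref{Yint}, and using the bounds on $F$ at the endpoints, we find $\int_0^1Y\,dt\le C$. Therefore
$$
C\ge Y(0)=\int\big(|\eta'|\,|\nabla\dot u_0|^2-\eta\langle\nabla\dot u_0,\nabla F\rangle\big)\mu,
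$$
which implies \eqref{Tangent}.
\end{proof}

\subsection{Convergence of the flow}

As in \cite{Z,TZ}, we first obtain convergence modulo automorphisms. As in \cite{TZ}, local stability then removes the automorphisms.

\begin{proof}[Proof of Theorem \ref{StabThm}]
The implications (v)$\Rightarrow$(iv)$\Rightarrow$(iii)$\Rightarrow$(ii) and (v)$\Rightarrow$(i) are immediate. We show that each of (i) and (ii) implies (v).

In either case there are times $t_j\to\infty$, and automorphisms $\Phi_j\in\operatorname{Aut}_0(M)$ preserving $\calK$, such that $\Phi_j^*\om(t_j)$ has bounded entropy. Under (ii), take $\Phi_j=\mathrm{id}$ and use Proposition \ref{UIProp}. Under (i), $\calK$ is $\operatorname{Aut}_0(M)$-invariant, and by Berman--Darvas--Lu \cite{BDL2} (building on \cite{DR}) there is $\delta>0$ with
$$
\calK(\vp)\ge\delta\inf_{\Phi\in\operatorname{Aut}_0(M)}J(\Phi^*\ovp)-C.
$$
Since $\calK$ decreases along the flow, \eqref{Compare} gives the claim.

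Let $\vp_j(t)$, $t\in[0,2]$, be the potential of the solution $\Phi_j^*\om(t_j+t)$. By Lemma \ref{EntLem} its entropy is bounded. By Proposition \ref{CzeroProp}, $F_j$, $P_j$ and $\vp_j$ are bounded on $[1,2]$. In particular, $\calK(\om(t))$ decreases to a finite limit, and
\begin{equation}\label{Dissip}
\int_1^2\|\nabla h_j\|^2dt\to0 .
\end{equation}
Apply Lemma \ref{SlopeLem} at times in $[1,2]$ where $\|\nabla h_j\|\to0$. As $\psi$ is arbitrary, the limit of $\calK(\om(t))$ is $\inf_\calH\calK$. By \eqref{Minimizer} and Ko\l odziej's H\"older estimate, a subsequence of $\vp_j(1)$ converges uniformly to a smooth cscK potential.

From now on we take this cscK metric as the reference form $\om$. The entropy bounds persist, so Proposition \ref{CzeroProp} still gives $|F_j|+|P_j|+|\vp_j|\le\Lambda$ on $[1,2]$. The limits below are uniform in $t\in[1,2]$.

We have $\calI(\vp_j(1))\to0$, so $\calI(\vp_j(t))\to0$ by Lemma \ref{EntLem} and \eqref{Dissip}. Since $\calI$ controls the Dirichlet energy with respect to $\om$, the H\"older estimate gives $\sup|\vp_j|\to0$. Then $\calJ(\vp_j)\to0$. As $\calK(\vp_j)\to0$, also $\Ent\vp_j\to0$. By Pinsker's inequality and the bound on $F_j$, it follows that $F_j\to0$ in $L^{2n}$.

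We claim that $\sup|P_j|\to0$. Drop the index $j$, and let $y_1,\dots,y_n$ be the eigenvalues of $\om$ with respect to $\ovp$. Since $\tr_\om\chi=\bar s$, for every $\delta>0$ we have
$$
|\Delta P|\le C\sum_i|y_i-1|\le\delta+C_\delta\sum_i(y_i-1-\log y_i)=\delta+C_\delta(F-\Delta\vp).
$$
Thus $\Delta(\pm P-C_\delta\vp)\ge-\delta-C_\delta|F|$, and \eqref{Green} yields
$$
\sup|P|\le C\delta+CC_\delta\big(\sup|\vp|+\|F\|_{L^{2n}(\mu)}\big).
$$
This proves the claim.

Proposition \ref{HigherProp}(b) now bounds $\vp_j(2)$ in every $C^k$ norm, so $\vp_j(2)\to0$ smoothly. Fix one large $j$. By the stability theorem of Chen--Zheng recalled in \S\ref{PrelimSec}, $\Phi_j^*\om(t)$ converges exponentially fast to a cscK metric. Hence so does $\om(t)$.
\end{proof}

\section{Remarks and open problems}\label{RemSec}

\subsection{Higher dimensions}
Lemma \ref{EntLem} and Proposition \ref{CzeroProp} show that, in any dimension, $F$, $P$ and $\vp$ stay bounded up to a finite singular time. The assumption $n=2$ enters Proposition \ref{HigherProp} only through \eqref{CaseA}. So the inequality of Theorem \ref{HardyThm} in dimension $n$ would imply Theorem \ref{ExistThm} and Corollary \ref{SurfCor} in that dimension. We do not know whether it holds for $n\ge3$. Our proof uses that $-\theta_0\w\theta_0$ is a measure and that $\int|\theta|^2\ovp^n$ is scale invariant, and both are special to surfaces.

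\subsection{The mode of convergence}
Condition (ii) of Theorem \ref{StabThm} cannot be replaced by weak convergence of the volume forms along a sequence. By compactness, that holds for every solution defined for all time, including the K\"ahler--Ricci flow on a Fano manifold with no K\"ahler--Einstein metric.

\subsection{Extremal metrics}
The question in \cite[\S7.4]{CR} also concerns extremal metrics, which we have not treated. It is natural to ask whether the results above hold for the modified flows of \cite{G,Si}.

\begin{thebibliography}{BBEGZ}

\bibitem[BB]{BB} R. Berman, B. Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics, J. Amer. Math. Soc. 30 (2017).

\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties, J. Reine Angew. Math. 751 (2019).

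\bibitem[BDL1]{BDL1} R. Berman, T. Darvas, C.H. Lu, Convexity of the extended K-energy and the large time behavior of the weak Calabi flow, Geom. Topol. 21 (2017).

\bibitem[BDL2]{BDL2} R. Berman, T. Darvas, C.H. Lu, Regularity of weak minimizers of the K-energy and applications to properness and K-stability, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[Be]{Be} B. Berndtsson, Probability measures associated to geodesics in the space of K\"ahler metrics, in: Algebraic and analytic microlocal analysis, Springer, 2018.

\bibitem[Bu]{Bu} N. Buchdahl, On compact K\"ahler surfaces, Ann. Inst. Fourier 49 (1999).

\bibitem[Ch]{Ch} X.X. Chen, The space of K\"ahler metrics, J. Differential Geom. 56 (2000).

\bibitem[CC1]{CC1} X.X. Chen, J. Cheng, On the constant scalar curvature K\"ahler metrics (I): a priori estimates, J. Amer. Math. Soc. 34 (2021).

\bibitem[CC2]{CC2} X.X. Chen, J. Cheng, On the constant scalar curvature K\"ahler metrics (II): existence results, J. Amer. Math. Soc. 34 (2021).

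\bibitem[CH]{CH} X.X. Chen, W. He, The complex Monge--Amp\`ere equation on compact K\"ahler manifolds, Math. Ann. 354 (2012).

\bibitem[CZ]{CZ} X.X. Chen, K. Zheng, The pseudo-Calabi flow, J. Reine Angew. Math. 674 (2013).

\bibitem[CT]{CT} J. Cheng, J. Tian, An improvement of regularity result for pseudo Calabi flow, arXiv:2603.19405.

\bibitem[CR]{CR} B. Clarke, Y.A. Rubinstein, Ricci flow and the metric completion of the space of K\"ahler metrics, Amer. J. Math. 135 (2013).

\bibitem[Da1]{Da1} T. Darvas, Comparison of the Calabi and Mabuchi geometries and applications to geometric flows, arXiv:1602.04309.

\bibitem[Da2]{Da2} T. Darvas, Weak geodesic rays in the space of K\"ahler potentials and the class $\mathcal E(X,\omega)$, J. Inst. Math. Jussieu 16 (2017).

\bibitem[DR]{DR} T. Darvas, Y.A. Rubinstein, Tian's properness conjectures and Finsler geometry of the space of K\"ahler metrics, J. Amer. Math. Soc. 30 (2017).

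\bibitem[FS]{FS} J.E. Forn\ae ss, N. Sibony, Harmonic currents of finite energy and laminations, Geom. Funct. Anal. 15 (2005).

\bibitem[G]{G} D. Guan, Extremal solitons and exponential $C^\infty$ convergence of the modified Calabi flow on certain $\mathbb{CP}^1$ bundles, Pacific J. Math. 233 (2007).

\bibitem[GPS]{GPS} B. Guo, D.H. Phong, J. Sturm, Green's functions and complex Monge--Amp\`ere equations, arXiv:2202.04715.

\bibitem[K1]{K1} S. Ko\l odziej, The complex Monge--Amp\`ere equation, Acta Math. 180 (1998).

\bibitem[K2]{K2} S. Ko\l odziej, H\"older continuity of solutions to the complex Monge--Amp\`ere equation with the right-hand side in $L^p$: the case of compact K\"ahler manifolds, Math. Ann. 342 (2008).

\bibitem[L]{L} A. Lamari, Courants k\"ahl\'eriens et surfaces compactes, Ann. Inst. Fourier 49 (1999).

\bibitem[O]{O} OpenAI, A finite-time singularity of Calabi flow on projective space, preprint, 2026, github.com/openai/math.

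\bibitem[R]{R} Y.A. Rubinstein, Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics, Adv. Math. 218 (2008).

\bibitem[Sc]{Sc} G. Schumacher, Positivity of relative canonical bundles and applications, Invent. Math. 190 (2012).

\bibitem[Si]{Si} S.R. Simanca, Heat flows for extremal K\"ahler metrics, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005).

\bibitem[St]{St} J. Streets, The consistency and convergence of K-energy minimizing movements, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[T]{T} G. Tian, On K\"ahler--Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$, Invent. Math. 89 (1987).

\bibitem[TZ]{TZ} J. Tian, K. Zheng, Pseudo-Calabi flow on toric variety, arXiv:2610.34340.

\bibitem[Y]{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I, Comm. Pure Appl. Math. 31 (1978).

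\bibitem[Z]{Z} K. Zhang, The Ricci iteration towards cscK metrics, arXiv:2311.15524.

\end{thebibliography}

\end{document}
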